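\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ue}{U}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Skr}{Skr}\DeclareMathOperator{\tp}{top}\DeclareMathOperator{\gr}{gr}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\q}{\mathfrak q}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}\newcommand{\LL}{\mathbb L}\newcommand{\one}{\mathbf 1}
\newcommand{\bC}{\mathbf C}\newcommand{\bE}{\mathbf E}\newcommand{\sA}{\mathsf A}
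\newcommand{\fd}{\text{-}\mathrm{f.d.mod}}\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Finite-dimensional representations of W-algebras and Soergel bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ue(\g,e)$ be the W-algebra of a nilpotent element $e$ of a complex semisimple Lie algebra $\g$. For minimal $e$ outside type $A$, Petukhov proved that its finite-dimensional modules are either completely reducible or governed by a zigzag algebra. We treat all $e$ and all central characters. We show that the finite-dimensional modules are the nilpotent modules of a graded algebra built from morphisms of Soergel bimodules. We determine exactly when this algebra is finite-dimensional. In that case it is weakly symmetric, and its Cartan matrix is expressed through Kazhdan--Lusztig structure constants. In particular, the category of finite-dimensional $\Ue(\g,e)$-modules has enough projective objects if and only if $e$ is rigid. Finally, we list all $e$ for which this category is semisimple.
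\end{abstract}
\maketitle

\section{Introduction}
Let $\g$ be a complex semisimple Lie algebra, $e\in\g$ a nilpotent element, and $\Ue(\g,e)$ the corresponding W-algebra. Much is known about the simple finite-dimensional $\Ue(\g,e)$-modules. I.~Losev~\cite{Lo1} classified them up to the action of a finite group in terms of primitive ideals, and I.~Losev and V.~Ostrik~\cite{LO} completed the classification for integral central characters.

This article is about the extensions between these modules. The closest earlier result is due to A.~Petukhov~\cite{Pe} and concerns the minimal nilpotent orbit of a simple $\g$. He proved that the category $\Ue(\g,e)\fd$ of finite-dimensional modules is semisimple if $\g$ is not simply-laced (types $C_n$ and $G_2$ are due to A.~Premet~\cite{Pr1}), and that in types $D$ and $E$ its regular block is the module category of a zigzag algebra. His proof uses Premet's generators and relations for the minimal W-algebra. For the minimal orbit in type $A$ see~\cite{LL,GS}. Other W-algebras of type $A$ can be studied as truncated shifted Yangians, see~\cite{KWWY}.

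We remove the assumptions on $e$, on $\g$ and on the central character. Theorem~\ref{T1} provides a graded algebra which takes the place of the zigzag algebra. Theorem~\ref{T2} says when it is finite-dimensional and describes its projective modules in that case. Theorem~\ref{T3} lists all $e$ for which $\Ue(\g,e)\fd$ is semisimple. The list contains two-parameter families in types $B$ and $D$, and seventeen nonzero orbits in the exceptional types.

Several ideas are borrowed. The action of Lusztig's asymptotic category~\cite{Lu2} on semisimple $\Ue(\g,e)$-modules comes from~\cite{BFO,LO}. Lifting coalgebras from this category to Soergel bimodules is an idea of M.~Mackaay, V.~Mazorchuk, V.~Miemietz, D.~Tubbenhauer and X.~Zhang~\cite{MMMTZ}, who also prove that the algebras underlying cell 2-representations are weakly symmetric. The condition that the boundary of an orbit has codimension at least $4$ is familiar from the quantization of orbits, see~\cite{LY}.

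Section~\ref{Smain} contains the statements. Sections~\ref{SW} and~\ref{Sproj} collect facts on W-algebras and on projective functors, and Section~\ref{Sas} deals with the asymptotic category. Theorems~\ref{T1}, \ref{T2} and~\ref{T3} are proved in Sections~\ref{S1}, \ref{S2} and~\ref{S3}. The Appendix contains a case-by-case statement on special orbits.

\section{Notation and the main results}\label{Smain}
Let $G$ be the adjoint group of $\g$, let $O=Ge$ and $\partial O=\bar O\setminus O$. Put $U=\Ue(\g)$ and $\W=\Ue(\g,e)$; the centres of these algebras are canonically identified. The orbit $O$ is \emph{rigid} if it is not induced from a proper Levi subalgebra. Fix a Cartan subalgebra $\h$, with roots $\Delta\supset\Delta^+$ and Weyl group $W$.

For $\lambda\in\h^*$ let $m_\lambda$ be the corresponding maximal ideal of the centre, normalized so that $m_{w\lambda}=m_\lambda$. We denote by $\W\fd^{m_\lambda}$ the category of finite-dimensional modules killed by a power of $m_\lambda$. Put
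$$\Delta^\Z=\{\alpha\in\Delta\mid\langle\lambda,\alpha^\vee\rangle\in\Z\}.$$
Let $\g^\Z$ be the reductive Lie algebra with Cartan subalgebra $\h$ and roots $\Delta^\Z$, and let $W^\Z$ be its Weyl group. We always choose $\lambda$ dominant for $\Delta^\Z\cap\Delta^+$. Its stabilizer $W_\lambda$ is then a standard parabolic subgroup of $W^\Z$, with longest element $w_\lambda$. Let $X_\lambda$ be the set of longest representatives of $W_\lambda\backslash W^\Z/W_\lambda$.

We write $\le$ for the two-sided Kazhdan--Lusztig preorder on $W^\Z$, with $1$ the smallest element. A two-sided cell $J$ determines a special nilpotent orbit $O^\Z(J)$ of $\g^\Z$, with $O^\Z(\{1\})=0$. It also determines an orbit $O(J)$ of $\g$ such that
\begin{equation}\label{Ej}
\sigma(O(J))=j_{W^\Z}^W\,\sigma(O^\Z(J)),\qquad \dim O(J)=\dim\g-\dim\g^\Z+\dim O^\Z(J).
\end{equation}
Here $\sigma$ is the Springer representation, $\sigma(0)$ is the sign, and $j$ is truncated induction. Every nilpotent orbit of $\g$ equals $O(J)$ for some $\lambda$ and $J$, see~\cite{BV1,Jo}. We call $J$ \emph{relevant} if $O(J)=O$ and $J_\lambda:=J\cap X_\lambda$ is not empty. For such $J$ let $\mathcal D$ be the set of Duflo involutions in $J_\lambda$, and put
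$$a=\mathbf a(J)-l(w_\lambda),$$
where $\mathbf a$ is Lusztig's function and $l$ is the length in $W^\Z$. A simple module $L\in\W\fd^{m_\lambda}$ determines a primitive ideal of $U$, and hence a Duflo involution $d(L)$ in a relevant cell, see Section~\ref{Sproj}. Let $\M_J$ be the Serre subcategory generated by the $L$ with $d(L)\in J$. Let $\LL$ be the direct sum of these $L$, each taken once.

Put $R=\mathrm S(\h)^{W_\lambda}$, with $\h$ in degree $2$. Let $B_w$ $(w\in X_\lambda)$ be the indecomposable self-dual singular Soergel $R$-bimodules for $W^\Z$, see~\cite{Wi}; in particular $B_{w_\lambda}=R$. We write tensor products of objects by juxtaposition. Let $h_{x,y,z}\in\Z[v^{\pm1}]$ be the graded multiplicity of $B_z$ in $B_xB_y$. It is the structure constant of the Kazhdan--Lusztig basis divided by $\sum_{u\in W_\lambda}v^{2l(u)-l(w_\lambda)}$. We denote by $\Hom^k_J$ the morphisms of degree $k$ modulo those which factor through sums of shifts of the $B_x$ with $x\not\le J$.

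The \emph{asymptotic category} $\mathcal A_J$ is a semisimple monoidal category with simple objects $t_w$ $(w\in J_\lambda)$ and
\begin{equation}\label{Eas}
\Hom(t_z,t_xt_y)=\Hom_J^{-a}(B_z,B_xB_y).
\end{equation}
It acts on the category $\M_J^{ss}$ of semisimple objects of $\M_J$, see Section~\ref{Sas}. Put
$$\sA(J)=\bigoplus_k\sA(J)_k,\qquad \sA(J)_k=\bigoplus_{w\in J_\lambda}\Hom_J^{a+k}(B_w,R)\otimes\Hom_\W(\LL,t_w\LL).$$
Let $f\otimes u$ and $f'\otimes u'$ belong to the summands labelled by $x$ and $y$. Write the map $(\id\otimes u')u\colon\LL\to t_xt_y\LL$ as $\sum_i(\phi_i\otimes\id)u_i$, where $\phi_i\colon t_{z_i}\to t_xt_y$ and $u_i\colon\LL\to t_{z_i}\LL$. Using~\eqref{Eas}, set
\begin{equation}\label{Eprod}
(f\otimes u)(f'\otimes u')=\sum_i\big((f\otimes f')\circ\phi_i\big)\otimes u_i .
\end{equation}

\begin{theorem}\label{T1}
Let $e$ and $\lambda$ be arbitrary.

a) The category $\W\fd^{m_\lambda}$ is the direct sum of the categories $\M_J$ over the relevant cells $J$.

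b) Formula~\eqref{Eprod} makes $\sA(J)$ a nonnegatively graded associative algebra, finite over $R$, with semisimple part of degree $0$. The category $\M_J$ is equivalent to the category of finite-dimensional $\sA(J)$-modules on which $\sA(J)_{>0}$ acts nilpotently.
\end{theorem}

A finite-dimensional algebra is \emph{weakly symmetric} if the projective cover of each simple module is also its injective hull.

\begin{theorem}\label{T2}
For a relevant cell $J$ the following conditions are equivalent:

a) $\M_J$ has enough projective objects,

b) $\g^\Z$ is semisimple and $O^\Z(J)$ is rigid,

c) $\sA(J)$ is finite-dimensional and weakly symmetric.

\noindent If they hold, then the projective cover $P(L)$ of a simple module $L$ with $d(L)=d$ has the class
$$[P(L)]=\sum_{z\in J_\lambda}h_{d,z,d}(1)\,[t_zL]$$
in the Grothendieck group. The category $\M_J$ is semisimple if and only if b) holds and $\mathbf a(J)=l(w_\lambda)$.
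\end{theorem}

\begin{corollary}\label{Crig}
The category $\Ue(\g,e)\fd$ has enough projective objects if and only if $O$ is rigid.
\end{corollary}

\begin{theorem}\label{T3}
Let $\g$ be simple. The category $\Ue(\g,e)\fd$ is semisimple if and only if $e=0$ or $O$ appears in Table~\ref{Tab1}.
\end{theorem}

\begin{table}[h!]\caption{}\label{Tab1}
$\begin{array}{|c|l|}\hline
\g&O\\\hline
B_n&(2^{2k},1^{2n+1-4k}),\quad 1\le k\le n/2\\
C_n&(2,1^{2n-2}),\quad n\ge2\\
D_n&(3,2^{2k-2},1^{2n+1-4k}),\quad 2\le k\le n/2\\
G_2&A_1,\ \tilde A_1\\
F_4&A_1,\ A_2+\tilde A_1,\ \tilde A_2+A_1\\
E_6&3A_1,\ 2A_2+A_1\\
E_7&(3A_1)',\ 4A_1,\ 2A_2+A_1\\
E_8&3A_1,\ 4A_1,\ 2A_2+A_1,\ 2A_2+2A_1,\ 2A_3,\ A_4+A_3,\ A_5+A_1\\\hline
\end{array}$
\end{table}

\begin{remark}\label{Rinput}
Apart from Soergel bimodules, the only input for $\sA(J)$ is the semisimple module category $\M_J^{ss}$. For integral $\lambda$ it is described in~\cite{LO}. We do not determine it for general nonintegral $\lambda$, and the criteria above do not depend on it. If left and right cells of $J$ meet in single elements, then $\mathcal A_J$ is a category of matrices of vector spaces. In this case $\sA(J)$ is a product of copies of the algebra $\bigoplus_{w\in J_\lambda}\Hom^\bullet_J(B_w,R)$. For $\g=\mathfrak{sl}(n)$ this always happens, and there is one copy.
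\end{remark}

\begin{remark}
Let $\lambda$ be regular, $\g^\Z$ semisimple, and $O^\Z(J)$ the minimal orbit of a simple factor of type $D$ or $E$. Remark~\ref{Rinput} applies, and the simple modules $L_s$ of each copy are labelled by the nodes of the Dynkin diagram of that factor. By Theorem~\ref{T2}, $P(L_s)$ has top and socle $L_s$, and its other composition factors are the $L_t$ with $t$ adjacent to $s$. As in~\cite{Pe}, this yields the zigzag algebra. The case $\g^\Z=\g$ is Petukhov's theorem. The orbits $A_2+3A_1$ and $D_5(a_1)+A_2$ of $E_8$ give the zigzag algebras of $D_8$ and $D_5$, see Section~\ref{S3}.
\end{remark}

\section{Properties of $\Ue(\g,e)$}\label{SW}
Let $G_e$ be the centralizer of $e$, and let $Q$ be the centralizer of an $\mathfrak{sl}(2)$-triple containing $e$. Then $\g_e=\q\oplus\mathfrak u$, where $\mathfrak u$ is the Lie algebra of the unipotent radical of $G_e$. The reductive group $Q$ acts on $\W$, and $\q$ embeds in $\W$. A $\W$-bimodule is \emph{equivariant} if it carries a compatible rational $Q$-action whose differential is the adjoint action of $\q$. We denote Skryabin's functor from $\W$-modules to $U$-modules by $\Skr$.

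\subsection{Harish-Chandra bimodules}
A Harish-Chandra bimodule is a finitely generated $U$-bimodule whose adjoint action integrates to $G$. We write $\Var$ for the associated variety.

\begin{theorem}[{\cite[Theorems~1.2.2, 1.3.1]{Lo1}, see also \cite{Gi,Lo2}}]\label{TLos}
There is an exact monoidal functor $X\mapsto X_\dagger$ from Harish-Chandra bimodules to equivariant $\W$-bimodules, bilinear over the centre, with the following properties.

a) $X\otimes_U\Skr(M)\cong\Skr(X_\dagger\otimes_\W M)$.

b) The functor identifies the quotient of $\{X\mid\Var X\subset\bar O\}$ by $\{X\mid\Var X\subset\partial O\}$ with a full subcategory of finite-dimensional equivariant bimodules which is closed under subquotients.

c) The map $L\mapsto I=\Ann\Skr(L)$ is a bijection from the $Q$-orbits of simple finite-dimensional $\W$-modules to the primitive ideals with $\Var(U/I)=\bar O$. Moreover $(U/I)_\dagger=\bigoplus\End_\C(L')$, where $L'$ runs over the orbit of $L$.
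\end{theorem}

\subsection{The loop filtration}
For a finite-dimensional $G$-module $V$ put $V\circledast M=(V\otimes U)_\dagger\otimes_\W M$. It corresponds to $V\otimes\Skr(M)$.

\begin{lemma}\label{Lloop}
Let $L,L'$ be finite-dimensional $\W$-modules. Make $N=\Hom_\C(L,L')$ a $\g_e$-module, with $\q$ acting through $\W$ and $\mathfrak u$ acting by zero. Then
$$\dim\Ext^1_\W(V\circledast L,L')\le\dim H^1(\g_e,V^*\otimes N).$$
\end{lemma}
\begin{proof}
The algebra $\W$ has a nonnegative filtration with $\gr\W=\Ue(\g_e)$, in which $\q$ has degree $0$ and $\mathfrak u$ has positive degrees~\cite[Theorem~3.8]{BGK}. Put $L$ and $L'$ in degree $0$. By~\cite[Section~5]{Go}, $V\circledast L$ has a filtration with associated graded $\g_e$-module $V\otimes\gr L$. Lift a graded free resolution of finite type of $V\otimes\gr L$ to a filtered free resolution $F_\bullet$ of $V\circledast L$. The complex $\Hom_\W(F_\bullet,L')$ has finite-dimensional filtered terms, and its associated graded complex computes $H^\bullet(\g_e,V^*\otimes N)$. The inequality follows.
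\end{proof}

\section{Projective functors and cells}\label{Sproj}
Projective covers in a category of objects of finite length will be taken among pro-objects.

Let $\mathcal H$ be the category of Harish-Chandra bimodules killed by a power of $m_\lambda$ on both sides, and put $\hat U=\varprojlim U/Um_\lambda^n$. The objects of $\mathcal H$ have finite length. Its simple objects $S_w$ are labelled by $w\in X_\lambda$, and their projective covers $\theta_w$ are the bimodules of the indecomposable projective functors~\cite{BG}. Since $\Hom(V\otimes\hat U,S_w)=\Hom_G(V,S_w)$,
\begin{equation}\label{Emult}
\theta_w\text{ is a summand of }V\otimes\hat U\text{ with multiplicity }\dim\Hom_G(V,S_w).
\end{equation}
The $\theta_w$ act on $\W\fd^{m_\lambda}$ by exact functors through Theorem~\ref{TLos}, and this action commutes with twisting by $Q$.

\begin{theorem}[\cite{So,St}; for nonintegral $\lambda$ see \cite{Vu}]\label{TSoe}
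The monoidal category of finite direct sums of the $\theta_w$ is equivalent to the completed category of singular Soergel $R$-bimodules. Here $\theta_w$ corresponds to $B_w$, the completed centre corresponds to the completion of $R$, and $\Hom(\theta_x,\theta_y)=\prod_k\Hom^k(B_x,B_y)$.
\end{theorem}

We use the following standard facts, see~\cite{Wi} and~\cite[Chapters~13--15, 18]{Lu1}.

1) $\Hom^\bullet(B_x,B_y)$ is finite over $R$, vanishes in negative degrees, and has dimension $\delta_{xy}$ in degree $0$.

2) $B_{x^{-1}}$ is left and right adjoint to $B_x$, and $x^{-1}$ lies in the two-sided cell of $x$.

3) $h_{x,y,z}$ has nonnegative coefficients, is invariant under $v\mapsto v^{-1}$, and vanishes unless $x\le z$ and $y\le z$.

4) For $x,y,z\in J_\lambda$ the degree of $h_{x,y,z}$ is at most $a$. The coefficients $\gamma_{x,y}^z$ of $v^a$ are the structure constants of a ring whose unit is the sum of the basis elements labelled by $\mathcal D$. One has $\sum_{d\in\mathcal D}\gamma^d_{x,x^{-1}}=1$.

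By adjunction,
\begin{equation}\label{Ecomp}
[\theta_xS_y:S_z]=\dim\Hom(\theta_{x^{-1}}\theta_z,S_y)=h_{x^{-1},z,y}(1).
\end{equation}
This number vanishes unless $x\le y$ and $z\le y$.

Next we recall the classification of primitive ideals~\cite{Ja,BV1,Jo}. The primitive ideals $I\supset m_\lambda$ correspond bijectively to the Duflo involutions $d\in X_\lambda$. The socle of $U/I$ is $S_d$, and its other composition factors have smaller associated varieties. One has $\Var S_w=\overline{O(J)}$ for $w\in J$, and $\Var S_w\subset\partial O(J)$ for $w<J$. In particular, distinct relevant cells are incomparable. We define $d(L)$ by this bijection and Theorem~\ref{TLos}c).

\begin{lemma}\label{LMJ}
Let $J$ be relevant. A module $M\in\W\fd^{m_\lambda}$ belongs to $\M_J$ if and only if $\theta_xM=0$ for all $x\not\le J$. The category $\M_J$ is stable under all $\theta_w$.
\end{lemma}
\begin{proof}
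Let $L$ be simple and $d=d(L)$. By Theorem~\ref{TLos}c), $\theta_xL\ne0$ if and only if $(\theta_xS_d)_\dagger\neq0$. Thus~\eqref{Ecomp} gives $\theta_xL=0$ for $x\not\le d$, and $\theta_dL\ne0$ because $h_{d,d,d}\neq0$. As relevant cells are incomparable, the first statement follows. The second one follows from it and 3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}a)]
Let $L\in\M_J$ and $L'\in\M_{J'}$ be simple, with $J\ne J'$, and put $d=d(L)$. Since $\theta_dL\ne0$, the adjunction map $\theta_d\theta_dL\to L$ is surjective. Its kernel $K$ lies in $\M_J$, so $\Hom(K,L')=0$. Also $\Ext^1(\theta_d\theta_dL,L')=\Ext^1(\theta_dL,\theta_dL')=0$, because $\theta_dL'=0$. Hence $\Ext^1(L,L')=0$.
\end{proof}

\section{The asymptotic category}\label{Sas}
Fix a relevant cell $J$. Let $\mathcal H_{\le J}$ and $\mathcal H_{<J}$ be the Serre subcategories generated by the $S_w$ with $w\le J$ and $w<J$, and put $\mathcal C=\mathcal H_{\le J}/\mathcal H_{<J}$. By Theorem~\ref{TLos}b) we regard $\mathcal C$ as a full subcategory of equivariant $\W$-bimodules, closed under subquotients and tensor products. We denote the image of $S_w$ $(w\in J_\lambda)$ by $t_w$.

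For a Soergel bimodule $B$, let $\theta$ be the corresponding projective pro-object of $\mathcal H$. Denote by $\bar B$ the image in $\mathcal C$ of the largest quotient of $\theta$ which is a pro-object of $\mathcal H_{\le J}$. For $w\in J_\lambda$ the pro-object $\bar B_w$ is the projective cover of $t_w$, and Theorem~\ref{TSoe} gives
\begin{equation}\label{Ehom}
\Hom_{\mathcal C}(\bar B_w,\bar B)=\prod_k\Hom^k_J(B_w,B).
\end{equation}

\begin{lemma}\label{Lunit}
The functor $B\mapsto\bar B$ is monoidal. The bimodule $\bar R$ equals $\hat\W:=\varprojlim_{M\in\M_J}\W/\Ann M$, and $\theta_wM=\bar B_wM$ for $M\in\M_J$.
\end{lemma}
\begin{proof}
Let $\mathcal I\subset\hat U$ be the sum of the images of all maps $\theta_x\to\hat U$ with $x\not\le J$. These $\theta_x$ kill $\mathcal H_{\le J}$ on both sides, by~\eqref{Ecomp} and its right-handed version. Hence so does $\mathcal I$. On the other hand, $\mathcal H_{\le J}$ is stable under projective functors on both sides, so $\theta/\theta\mathcal I$ and $\theta/\mathcal I\theta$ are pro-objects of $\mathcal H_{\le J}$. Therefore both equal the largest quotient considered above, and the functor is monoidal.

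By Lemma~\ref{LMJ}, the quotients $(\hat U/(\mathcal I+\hat Um_\lambda^n))_\dagger$ of $\W$ belong to $\M_J$, and every object of $\M_J$ is a module over one of them. This proves the remaining statements.
\end{proof}

Let $\one$ be the quotient of $\hat\W$ by its radical. It is a finite-dimensional semisimple algebra, and $\one=\bigoplus_{d\in\mathcal D}t_d$ by Theorem~\ref{TLos}c). Since $Q$ is reductive, the finite-dimensional equivariant $\one$-bimodules form a semisimple rigid monoidal category. An object of $\mathcal C$ is semisimple if and only if it is a $\one$-bimodule. So the semisimple objects of $\mathcal C$ form a monoidal category $\mathcal A_J$ with unit $\one$, which acts on $\M_J^{ss}$. The top, i.e.\ the largest semisimple quotient, of $X\in\mathcal C$ is $\one X\one$, and the top of $M\in\M_J$ is $\one M$. In particular,
\begin{equation}\label{Etop}
\tp(\theta_wL)=t_wL\qquad(w\in J_\lambda,\ L\in\M_J^{ss}).
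\end{equation}

By~\eqref{Ehom}, $\mathcal C$ is the category of finite-dimensional nilpotent modules over the graded algebra $\bigoplus_{x,y\in J_\lambda}\Hom_J^\bullet(B_x,B_y)$. The tensor product is right exact, so it can be computed from projective presentations. This has two consequences. First, $\mathcal C$ and its tensor product depend only on $(W^\Z,\h,W_\lambda,J)$. Second, a tensor product of graded objects is graded.

We place each $t_w$ in degree $a$, and we denote by $\Theta t_w$ the shift of $\bar B_w$ which is generated in degree $a$. We extend $\Theta$ additively to $\mathcal A_J$.

\begin{proposition}\label{Plow}
The category $\mathcal A_J$ is rigid. For $n\ge0$ and $X_1,\dots,X_n\in\mathcal A_J$, the object $\Theta X_1\cdots\Theta X_n$ lives in degrees $\ge a$, and the kernel of its projection onto $X_1\cdots X_n$ is its part of degree $>a$. For $n=0$ this projection is $\bar R\to\one$. Consequently, for $X_0\in\mathcal A_J$,
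\begin{equation}\label{Elow}
\Hom^0(\Theta X_0,\Theta X_1\cdots\Theta X_n)=\Hom_{\mathcal A_J}(X_0,X_1\cdots X_n),
\end{equation}
and there are no morphisms of negative degree between these objects. In particular, \eqref{Eas} holds.
\end{proposition}
\begin{proof}
By 3) and 4), $\Theta t_x\,\Theta t_y$ is the direct sum of $\gamma^z_{x,y}$ copies of each $\Theta t_z$ and of projective objects generated in degrees $>a$. So for $n\ge1$ the product lives in degrees $\ge a$. The kernel of the projection is covered by similar products in which one factor is shifted upwards, so it lives in degrees $>a$. In particular, $t_xt_y$ lives in degrees $\ge a$ and contains $\gamma_{x,y}^z$ copies of $t_z$ in degree $a$. It remains to treat $n=0$, and to show that $t_xt_y$ is concentrated in degree $a$.

Give $\one$ the grading induced from $\bar R$, so that $\one t_d\cong t_d$ as graded objects. The object $t_dt_d$ is simple and $\gamma_{d,d}^d=1$, so also $t_dt_d\cong t_d$ as graded objects. Hence each summand $t_d$ of $\one$ sits in degree $a$. Since $\one$ is the top of $\bar R$, the case $n=0$ follows from 1).

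By 4), both $t_xt_{x^{-1}}$ and $t_{x^{-1}}t_x$ contain a summand of $\one$ in degree $a$. In the semisimple rigid category of equivariant $\one$-bimodules this means that $t_{x^{-1}}$ is dual to $t_x$. Thus $\mathcal A_J$ is rigid. The evaluation and the coevaluation span one-dimensional spaces of morphisms, so they are homogeneous of degree $0$. Therefore the isomorphism
$$\Hom(t_z,t_xt_y)\cong\Hom(t_{x^{-1}}t_z,t_y)$$
preserves degrees. The left side lives in degrees $\ge0$ and the right side in degrees $\le0$. As $t_xt_y$ is semisimple, it is concentrated in degree $a$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S1}
The idea is to make a projective generator of $\M_J$ into a comodule over a graded coalgebra. Put
$$\bE=\bigoplus_{w\in J_\lambda}t_w\otimes\Hom(\LL,t_w\LL)^*.$$
There is a tautological map $c\colon\LL\to\bE\LL$ which induces isomorphisms
\begin{equation}\label{EE}
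\Hom(\bE,X)\cong\Hom(\LL,X\LL)\qquad(X\in\mathcal A_J).
\end{equation}
The maps $(\id\otimes c)c$ and $\id_\LL$ correspond to a comultiplication and a counit on $\bE$, and $c$ makes $\LL$ an $\bE$-comodule.

Put $\bC=\Theta\bE$. By~\eqref{Elow} with $n=2,0$, the structure maps of $\bE$ lift uniquely to maps $\bC\to\bC\bC$ and $\bC\to\bar R$ of degree $0$. By~\eqref{Elow} with $n=3,1$, they make $\bC$ a coalgebra. By construction, the convolution algebra $\Hom^\bullet(\bC,\bar R)$ is $\sA(J)$ with the product~\eqref{Eprod}. It is finite over $R$ by 1). By Proposition~\ref{Plow} it is nonnegatively graded, and $\sA(J)_0=\Hom(\bE,\one)=\End(\LL)^{op}$.

Let $\mathcal K$ be the category of $\bC$-comodules in $\M_J$. It is abelian, since $\bC$ acts by an exact functor. The forgetful functor $\mathcal K\to\M_J$ is exact and has the exact right adjoint $M\mapsto\bC M$.

Let $\mathcal K_0$ be the category of $\bE$-comodules in $\M_J^{ss}$. These are the modules over the dual algebra, which is the internal endomorphism algebra of the generator $\LL$. Hence $\mathcal K_0$ is the category of $\mathcal A_J$-module endofunctors of $\M_J^{ss}$. The endofunctors of a semisimple module category over a multi-fusion category form a semisimple category~\cite[Theorem~2.18]{ENO}, so $\mathcal K_0$ is semisimple.

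For $M\in\mathcal K$ the map $M\to\bC M\to\bE M=\bE\tp M$ factors through $\tp M$. This defines a functor $\tp\colon\mathcal K\to\mathcal K_0$, and $\tp(\bC\LL)=\bE\LL$ by~\eqref{Etop}.

\begin{lemma}\label{Lcof}
The object $\bC\LL$ of $\mathcal K$ is semisimple. It has a direct summand $N$ with $\tp N\cong(\LL,c)$ in $\mathcal K_0$.
\end{lemma}
\begin{proof}
By adjunction and~\eqref{Etop},
$$\End_{\mathcal K}(\bC\LL)=\Hom_\W(\bC\LL,\LL)=\Hom_\W(\bE\LL,\LL)=\End_{\mathcal K_0}(\bE\LL).$$
Both adjunctions are given by composing with the counits, so this bijection is the algebra map induced by $\tp$. Hence direct sum decompositions of $\bE\LL$ lift to $\bC\LL$. The map $c$ embeds $\LL$ in $\bE\LL$ as a subcomodule, hence as a summand, and this gives $N$.

In the same way $\bC\LL=\bigoplus N_i$, where each $\tp N_i$ is simple in $\mathcal K_0$. Let $N'\subset N_i$ be a nonzero subcomodule. The inclusion $N'\to\bC\LL$ is adjoint to a nonzero map $N'\to\LL$, which factors as
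$$N'\to\tp N'\to\tp N_i\to\LL .$$
So $\tp N'\to\tp N_i$ is a nonzero morphism of $\mathcal K_0$, and is therefore surjective. By Nakayama's lemma $N'=N_i$. Thus $N_i$ is simple.
\end{proof}

\begin{lemma}\label{Lcoact}
The projective cover $P$ of $\LL$ over $\hat\W$ has a coaction $\kappa\colon P\to\bC P$ which induces $c$ on the top.
\end{lemma}
\begin{proof}
Let $P$ be the projective cover of $N$ in $\mathcal K$. The functor $\Hom_\W(P,M)=\Hom_{\mathcal K}(P,\bC M)$ is exact in $M$, so $P$ is a projective pro-object of $\M_J$. Since $\bC\LL$ is semisimple,
$$\Hom_\W(P,\LL)=\Hom_{\mathcal K}(P,\bC\LL)=\Hom_{\mathcal K}(N,\bC\LL)=\Hom_\W(N,\LL).$$
Hence $P\to N$ induces an isomorphism $\tp P\cong\tp N=(\LL,c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}b)]
For $X\in\mathcal C$ consider the map
$$\Hom_{\mathcal C}(\bC,X)\to\Hom_\W(P,XP),\qquad f\mapsto(f\otimes\id)\kappa .$$
Both sides are exact in $X$, because $\bC$ is projective in $\mathcal C$ and $P$ is a summand of $\hat\W$. If $X$ is simple, then $XP=X\LL$ is semisimple and the map is~\eqref{EE}. By induction on the length, it is bijective for all $X$. Passing to the limit over the quotients of $\bar R=\hat\W$, we obtain a bijection
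$$\prod_k\sA(J)_k=\Hom_{\mathcal C}(\bC,\bar R)\longrightarrow\End_\W(P)^{op}.$$
It is an algebra map because $\kappa$ is a coaction, and it is linear over the completed centre. Since $P$ is a projective generator for $\hat\W$, the functor $\Hom_\W(P,\cdot)$ is the required equivalence.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S2}
\subsection{Projective modules}
Consider the following property of $\M_J$:
\begin{equation}\tag{P}
\Ext^1_\W(\theta_xL,L')=0\text{ for all }x\in J_\lambda\text{ and all simple }L,L'\in\M_J .
\end{equation}
It says that the modules $\theta_xL$ are projective. By adjunction they are then also injective.

\begin{proposition}\label{Pvan}
Assume that $\q$ is semisimple and that $\partial O$ is empty or has codimension at least $4$ in $\bar O$. Then (P) holds.
\end{proposition}
\begin{proof}
Let $N$ be as in Lemma~\ref{Lloop}. Since $\q$ is semisimple, the Hochschild--Serre sequence gives
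$$H^1(\g_e,V^*\otimes N)=\big(H^1(\mathfrak u,V^*)\otimes N\big)^\q .$$
Only the largest summand $N_0\subset N$ which integrates to $Q^\circ$ contributes. So this space equals
$$H^1(G_e^\circ,V^*\otimes N_0)=\Hom_G(V,H),\qquad H:=H^1(G/G_e^\circ,\mathcal E),$$
where $\mathcal E$ is the homogeneous bundle with fibre $N_0$. If $e=0$, then $H=0$ and we are done. Let $e\ne0$.

The direct image of $\mathcal E$ under the finite covering $G/G_e^\circ\to O$ is a vector bundle on the smooth variety $O$. As $\partial O$ has codimension at least $3$, its first higher direct image under $O\to\bar O$ is coherent, by Grothendieck's finiteness theorem~\cite[Expos\'e~VIII, 2.3]{SGA}. This sheaf is supported on $\partial O$, and $\bar O$ is affine. Thus $H$ is a finitely generated $G$-equivariant $\C[\bar O]$-module supported on $\partial O$.

Suppose that $\Ext^1(\theta_xL,L')\ne0$. By~\eqref{Emult} and Lemma~\ref{Lloop}, for all $V$ we have
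\begin{equation}\label{Eineq}
\dim\Hom_G(V,S_x)\le\dim\Ext^1_\W(V\circledast L,L')\le\dim\Hom_G(V,H).
\end{equation}
For a rational $G$-module $Y$, let $n_Y(k)$ be the total dimension of its isotypic components whose highest weights have height at most $k$.

The $k$-th term of a good filtration of $S_x$ only involves highest weights whose height is bounded by a linear function of $k$. Since $\Var S_x=\bar O$, we get $n_{S_x}(k)\ge c_1k^{\dim O}$ for large $k$, with $c_1>0$.

On the other hand, the simple module of highest weight $\nu$ occurs in the functions on the nilpotent cone only in degrees not exceeding the height of $\nu$, see~\cite{Ko}. Let $H_0\subset H$ be a finite-dimensional $G$-stable generating subspace. Then the components counted by $n_H(k)$ lie in $\C[\bar O]_{\le k+c_2}H_0$ for a constant $c_2$. Hence $n_H(k)\le c_3k^{\dim\partial O}$ for large $k$. This contradicts~\eqref{Eineq}.
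\end{proof}

Some rigid orbits have a boundary of codimension $2$, and condition b) of Theorem~\ref{T2} does not even require $O$ to be rigid. The next lemma allows us to work with $O^\Z(J)$ instead of $O$.

\begin{lemma}\label{Ltrans}
Property (P) holds if and only if $\bar B_xt_y\bar B_z$ is projective in $\mathcal C$ for all $x,y,z\in J_\lambda$. In particular, it depends only on $(W^\Z,\h,W_\lambda,J)$.
\end{lemma}
\begin{proof}
As a bimodule, $t_y$ is a direct sum of bimodules $L\otimes_\C L'^*$ with $L,L'$ simple. The dual of $L'^*\otimes_\W\bar B_z$ is $\Hom_\W(\bar B_z,L')=\theta_{z^{-1}}L'$. Therefore $\bar B_xt_y\bar B_z$ is a direct sum of the bimodules
\begin{equation}\label{Ebim}
\theta_xL\otimes_\C(\theta_{z^{-1}}L')^* .
\end{equation}
If (P) holds, these are projective $\hat\W$-bimodules. Morphisms in $\mathcal C$ are the $Q$-invariant bimodule maps and $Q$ is reductive, so $\bar B_xt_y\bar B_z$ is projective in $\mathcal C$.

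Conversely, assume that these objects are projective. Then they are direct sums of the $\bar B_w$. Each $\bar B_w$ is a projective left $\hat\W$-module, because $\Hom_\W(\bar B_w,\cdot)=\theta_{w^{-1}}$ is exact. Take $y=z=d(L)$. The summand~\eqref{Ebim} with $L'=L$ occurs, and $\theta_zL\ne0$. Hence $\theta_xL$ is projective.
\end{proof}

\subsection{Induced orbits}
\begin{lemma}\label{Lind}
Let $O$ be induced from an orbit $O'$ of a proper Levi subalgebra $\mathfrak l$. Then there is a regular $\mu$ such that $\W\fd^{m_\mu}$ does not have enough projective objects. If $O'$ is special, $\mu$ can be chosen integral.
\end{lemma}
\begin{proof}
Choose a simple highest weight $\mathfrak l$-module $Y$ with regular central character whose annihilator has associated variety $\bar O'$. Take its highest weight integral if $O'$ is special. Let $\mathfrak p=\mathfrak l\oplus\mathfrak n$ be a parabolic subalgebra. After twisting $Y$ by a generic integral character, the module induced from $\mathfrak p$ has a regular central character $m_\mu$.

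Let $\xi\ne0$ be a character of $\mathfrak l$, and let $\mathfrak l$ act on $\C[t]/(t^k)$ by $t\xi$. Denote by $M_k$ the $\g$-module induced from $Y\otimes\C[t]/(t^k)$, and by $I_k$ its annihilator. For a highest weight module, the variety of the annihilator is swept out by the variety of the module~\cite{BB}. Hence $\Var(U/I_1)=G(\bar O'+\mathfrak n)=\bar O$. Since $I_1^k\subset I_k\subset I_1$, also $\Var(U/I_k)=\bar O$.

A central element $z$ acts on $M_k$ by its value at $\mu+t\xi$. As $\mu$ is regular, some $z\in m_\mu$ acts by $t$. Then $z^{k-1}(U/I_k)\cong U/I_1$, so $z^{k-1}$ does not kill the finite-dimensional module $(U/I_k)_\dagger$. Thus no power of $m_\mu$ kills the whole category $\W\fd^{m_\mu}$. This category has finitely many simple objects, so it cannot have enough projective objects.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Theorem~\ref{T1}, condition a) is equivalent to $\dim\sA(J)<\infty$. In particular c) implies a). Since $t_w\LL\neq0$, condition a) means that all the spaces $\Hom^\bullet_J(B_w,R)$ with $w\in J_\lambda$ are finite-dimensional. So a), like (P), depends only on $(W^\Z,\h,W_\lambda,J)$. If $\g^\Z$ is semisimple, we may therefore test both properties after replacing $(\g,O)$ by $(\g^\Z,O^\Z(J))$, and $\lambda$ by an integral weight with the same stabilizer.

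Assume b). After this replacement, Propositions~\ref{Papp}b) and~\ref{Pvan} give (P). Hence (P) holds for the original data. Let $d=d(L)$. The module $\theta_dL$ is projective and injective, and its top is $t_dL=L$. For simple $L'$ we have $\Hom(L',\theta_dL)=\Hom(t_dL',L)$, so its socle is also $L$. This proves c), and shows that $P(L)=\theta_dL=(\bar B_dt_d)L$.

Tensoring with $L$ is exact on right $\one$-modules, so~\eqref{Ecomp} gives the formula for $[P(L)]$. If $a=0$, then $h_{d,z,d}=\gamma_{d,z}^d=\delta_{z,d}$ and $P(L)=L$. If $a>0$, then $h_{d,d,d}$ contains both $v^a$ and $v^{-a}$, so $P(L)\ne L$. Once we know that a) implies b), this proves the last statement of the theorem.

Assume now that b) fails. If the centre $\mathfrak z$ of $\g^\Z$ is nonzero, then the Soergel bimodules and their morphisms are obtained from those for $[\g^\Z,\g^\Z]$ by tensoring with $\mathrm S(\mathfrak z)$. So the nonzero space $\Hom_J^\bullet(B_d,R)$ is infinite-dimensional, and a) fails.

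Otherwise we may assume that $\lambda$ is integral, and that $O$ is special and not rigid. By Proposition~\ref{Papp}a) and Lemma~\ref{Lind}, there is a regular integral $\mu$ for which $\W\fd^{m_\mu}$ does not have enough projective objects. Take $\mu$ dominant, and let $T$ be the translation functor from $\mu$ to $\lambda$, with adjoint $T^*$. Since $TT^*$ is a sum of copies of the identity, $T$ is nonzero on some simple module $L''$, and hence on all its $Q$-conjugates.

Let $L'\in\W\fd^{m_\mu}$ be simple. Every left cell of $J$ meets every right cell, so there is $x\in J$ with $t_{d(L'')}t_xt_{d(L')}=t_x$. Then $t_xL'$ is a nonzero sum of conjugates of $L''$. Thus $F=T\theta_x$ does not kill $L'$. If a) held, there would be a projective module $P'$ with a surjection onto $FL'$. By adjunction the projective module $F^*P'$ would map onto $L'$. As $L'$ is arbitrary, this contradicts the choice of $\mu$.
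\end{proof}

\begin{proof}[Proof of Corollary~\ref{Crig}]
If $O$ is not rigid, apply Lemma~\ref{Lind}. Conversely, suppose that b) fails for some $\lambda$ and some relevant $J$. By Proposition~\ref{Papp}a), $O^\Z(J)$ is induced from a special orbit of a Levi subalgebra $\mathfrak k\subset\g^\Z$ which is not semisimple; we allow $\mathfrak k=\g^\Z$. Let $\mathfrak l\subset\g$ be the proper Levi subalgebra whose roots are those in the span of the roots of $\mathfrak k$. Then $\mathfrak l^\Z=\mathfrak k$. By~\eqref{Ej} for $\mathfrak l$, the special orbit of $\mathfrak k$ determines an orbit $O'$ of $\mathfrak l$. Truncated induction is transitive, and from a Levi subalgebra it corresponds to induction of orbits~\cite{LS}. Hence $O$ is induced from $O'$.
\end{proof}

\section{Proof of Theorem~\ref{T3}}\label{S3}
By a \emph{datum} for $O$ we mean a pair $(\g^\Z,O^\Z(J))$ with $O(J)=O$. We call it \emph{trivial} if $O^\Z(J)=0$. Every orbit has a datum, and every datum comes from a regular $\lambda$. Moreover $\mathbf a(J)=0$ only for $J=\{1\}$, and this cell meets $X_\lambda$ only for regular $\lambda$. Thus Theorem~\ref{T2} and Corollary~\ref{Crig} give the following.

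\begin{lemma}\label{Ldata}
The category $\W\fd$ is semisimple if and only if $O$ is rigid and all its data are trivial. In any datum for a rigid orbit, $\g^\Z$ is semisimple and $O^\Z(J)$ is rigid.
\end{lemma}

The case $e=0$ is Weyl's theorem. A nonzero special orbit has the nontrivial datum $(\g,O)$. So we only have to examine nonspecial rigid orbits, and type $A$ has none. The semisimple algebras $\g^\Z$ are Langlands dual to those obtained by deleting one node from the extended Dynkin diagram of $\g^\vee$.

\subsection{Classical types}
We use the Springer correspondence as in~\cite[Chapter~10]{CM}. In types $B$ and $C$ the representations of $W$ are labelled by pairs of partitions $(\alpha,\beta)$. The sign is $(\emptyset,1^n)$, and $(\alpha,\beta)$ is special if and only if $\alpha_i+1\ge\beta_i\ge\alpha_{i+1}$ for all $i$. In type $D$ the pairs are unordered, and we write them with $|\alpha|\ge|\beta|$. The sign is $(1^n,\emptyset)$, and $(\alpha,\beta)$ is special if and only if $\alpha_i\ge\beta_i\ge\alpha_{i+1}-1$. In the three cases below, truncated induction takes special representations $(\alpha,\beta)$ and $(\alpha',\beta')$ of the two factors to the row by row sum $(\alpha+\alpha',\beta+\beta')$, see~\cite{Lu3}.

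\emph{Type $B_n$.} Here $\g^\Z=B_k\oplus B_{n-k}$ with $k\le n/2$. For $k\ge1$ the trivial datum gives $(\emptyset,(2^k,1^{n-2k}))$, which corresponds to the rigid orbit $(2^{2k},1^{2n+1-4k})$. In any datum for this orbit $\alpha=\alpha'=\emptyset$. The only special representation with $\alpha=\emptyset$ is the sign, so the datum is trivial.

\emph{Type $D_n$.} Here $\g^\Z=\g$, or $\g^\Z=D_k\oplus D_{n-k}$ with $2\le k\le n/2$. In the second case the trivial datum gives $((2^k,1^{n-2k}),\emptyset)$, which corresponds to the rigid orbit $(3,2^{2k-2},1^{2n+1-4k})$. This orbit is not special, so any datum for it has two nonzero factors. Then $\beta=\beta'=\emptyset$ and $\alpha_1=\alpha'_1=1$, so the datum is trivial.

\emph{Type $C_n$.} Here $\g^\Z=\g$, or $\g^\Z=C_p\oplus D_q$ with $p+q=n$ and $q\ge2$. In the second case the trivial datum gives $(1^q,1^p)$. For $p=0$ this is the minimal orbit. Its only datum is the trivial one, since $(1^n,\emptyset)$ is neither special nor a sum of two nonempty pairs. Let $p\ge1$. If $q\le p+1$, then $(1^q,1^p)$ is special in type $C_n$. Otherwise it is special in type $D_n$. In both cases it is not the sign, so the orbit has a nontrivial datum.

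\subsection{Exceptional types}
We use the tables of orbits in~\cite[Section~13]{Ca} and the list of rigid orbits in~\cite{Pr2}. In types $G_2$, $F_4$ and $E_6$, every semisimple $\g^\Z\ne\g$ has only factors of types $A$, $B_3$ and $C_4$. By Proposition~\ref{Papp}c) these have no nonzero special rigid orbits. So all nonspecial rigid orbits satisfy the condition of Lemma~\ref{Ldata}, and these are the orbits of Table~\ref{Tab1}.

For $E_7$ and $E_8$, Table~\ref{Tab2} lists the values of $\dim O$ given by~\eqref{Ej} and Proposition~\ref{Papp}c).

\begin{table}[h!]\caption{}\label{Tab2}
$\begin{array}{|c|l|l|l|}\hline
\g&\g^\Z&O^\Z=0&O^\Z\ne0\text{ rigid}\\\hline
E_7&D_6A_1&64&82,\ 92\\
&A_7,\ A_5A_2,\ A_3A_3A_1&70,\ 90,\ 100&\\\hline
E_8&E_7A_1&112&146,\ 164,\ 194\\
&D_8&128&154,\ 172,\ 182\\
&E_6A_2&162&184\\
&D_5A_3&188&202\\
&A_8,\ A_7A_1,\ A_4A_4,\ A_5A_2A_1&168,\ 182,\ 200,\ 202&\\\hline
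\end{array}$
\end{table}

The nonspecial rigid orbits of $E_7$ are $(3A_1)'$, $4A_1$, $2A_2+A_1$ and $(A_3+A_1)'$, of dimensions $64$, $70$, $90$ and $92$. The first three have no nontrivial datum, and the last one has no trivial datum.

There are twelve nonspecial rigid orbits in $E_8$.

$\bullet$ The orbits $3A_1$, $4A_1$, $2A_2+A_1$, $2A_2+2A_1$, $2A_3$ and $A_4+A_3$ have dimensions $112$, $128$, $162$, $168$, $188$ and $200$. They have no nontrivial datum.

$\bullet$ The orbits $A_2+3A_1$, $A_3+A_1$ and $A_3+2A_1$ have dimensions $154$, $164$ and $172$. They have no trivial datum.

$\bullet$ The orbit $A_3+A_2+A_1$ is the only nilpotent orbit of dimension $182$. Hence it has a nontrivial datum.

$\bullet$ The orbits $A_5+A_1$ and $D_5(a_1)+A_2$ have dimension $202$. Table~\ref{Tab2} offers two data of this dimension, so each orbit has exactly one. The truncated induction of the sign from $A_5A_2A_1$ corresponds to $A_5+A_1$, see the tables in~\cite{Som}. Thus the datum of $A_5+A_1$ is trivial and that of $D_5(a_1)+A_2$ is not.

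This completes the proof of Theorem~\ref{T3}.\qed

\section{Appendix: Special rigid orbits}
\begin{proposition}\label{Papp}
Let $O$ be a special nilpotent orbit of a semisimple Lie algebra.

a) If $O$ is not rigid, then it is induced from a special orbit of a proper Levi subalgebra.

b) If $O$ is rigid, then $\q$ is semisimple and $\partial O$ is empty or has codimension at least $4$.

c) There are no nonzero special rigid orbits in types $A_n$, $B_3$ and $C_4$. Their dimensions are $14$ in $D_5$; $18,28$ in $D_6$; $26,44,54$ in $D_8$; $22$ in $E_6$; and $34,52,82$ in $E_7$.
\end{proposition}
\begin{proof}
We may assume that the algebra is simple. In type $A$ all orbits are special and only $0$ is rigid.

\emph{Types $B$, $C$, $D$.} We use~\cite[Chapters~6,~7]{CM}. Let $p$ be the partition of $O$. Call a part \emph{orthogonal} if it is odd in types $B,D$, or even in type $C$. The orbit is special if and only if every even (type $B$), respectively odd (types $C,D$), column length of $p$ occurs an even number of times. It is rigid if and only if the column lengths are distinct and no orthogonal part has multiplicity exactly $2$.

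Suppose that $p$ has two columns of length $i$. Then $O$ is induced from a Levi subalgebra $\mathfrak{gl}(i)\oplus\g'$, from the orbit of $\g'$ obtained by deleting these columns. This orbit is special. Suppose next that the column lengths are distinct, so that all of them have the unrestricted parity. If $p_i=p_{i+1}$ is an orthogonal part of multiplicity $2$, then $O$ is induced in the same way from the orbit obtained by deleting the columns of lengths $i+1$ and $i-1$. This orbit is again special. This proves a).

The centre of $\q$ comes from the orthogonal parts of multiplicity $2$. By the list of minimal degenerations in~\cite{KP}, a degeneration of codimension $2$ requires two columns of equal length. This proves b). Finally, the two criteria show that $B_3$ and $C_4$ have no nonzero special rigid orbits. In $D_n$ with $n=5,6,8$ they leave the orbits $(2^{2k},1^{2n-4k})$ with $2n-4k\ge4$, of dimension $2k(2n-2k-1)$.

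\emph{Exceptional types.} The orbit $O$ is the Spaltenstein dual of an orbit $O^\vee$ of $\g^\vee$. If $O^\vee$ meets a proper Levi subalgebra, then $O$ is induced from a special orbit of the dual Levi subalgebra~\cite[Appendix]{BV2}. It remains to consider the duals of the distinguished orbits. The nonzero ones are listed in Table~\ref{Tab3}, see~\cite[Section~13]{Ca}.

\begin{table}[h!]\caption{}\label{Tab3}
$\begin{array}{|c|l|l|}\hline
\g&\text{even orbits}&\text{rigid orbits }(\dim O;\ \q)\\\hline
G_2&G_2(a_1)&\\\hline
F_4&F_4(a_3)&\tilde A_1\,(22;A_3),\ A_1+\tilde A_1\,(28;2A_1)\\\hline
E_6&A_2&A_1\,(22;A_5)\\\hline
E_7&A_2,\ D_4(a_1)&A_1\,(34;D_6),\ 2A_1\,(52;B_4A_1),\ A_2+2A_1\,(82;3A_1)\\\hline
E_8&A_2,\ 2A_2,\ D_4(a_1),&A_1\,(58;E_7),\ 2A_1\,(92;B_6),\ A_2+A_1\,(136;A_5),\\
&D_4(a_1)+A_2,\ E_8(a_7)&A_2+2A_1\,(146;B_3A_1),\ D_4(a_1)+A_1\,(176;3A_1)\\\hline
\end{array}$
\end{table}

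A nonzero even orbit is induced from the zero orbit of a proper Levi subalgebra, which proves a). So the last column contains all nonzero special rigid orbits. For each of them $\q$ is semisimple, and the closure contains no orbit of codimension $2$, see the diagrams in~\cite{FJLS}. This proves b) and c).
\end{proof}

\end{document}
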